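\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\HP}{\mathbb{HP}}

\begin{document}
\title{Compact complex fourfolds that are rationally $3$-connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a simply connected compact complex fourfold with $b_2=b_3=0$. It has the rational homotopy type of $\HP^2\#\HP^2\#(S^4\times S^4)$, the smallest one allowed by the Riemann--Roch theorem, and it is $3$-connected after inverting $6$. It is fibered over $\PP^1$ by complex tori, which are smoothings of normal crossing varieties. We also build infinitely many compact complex fourfolds with $b_1=b_2=b_3=0$, fundamental group of order two and unbounded signature.
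\end{abstract}
\maketitle

\section{Introduction}

A closed manifold of real dimension $2n$ is \emph{highly connected} if it is $(n-1)$-connected. We call it \emph{rationally highly connected} if it is simply connected and $b_i=0$ for $0<i<n$. For $n\ge3$ such a manifold has no K\"ahler metric. These manifolds are basic test cases for Yau's problem of whether every compact almost complex manifold of complex dimension at least three has a complex structure (\cite{SY}).

For odd $n$, the product $S^n\times S^n$ is complex (\cite{CE}). For $n=3$ much more is known. Clemens, Friedman, Lu and Tian obtained the connected sums of copies of $S^3\times S^3$ by smoothing nodal threefolds (\cite{Fr, LT}), and complex structures on $S^6$ were found recently (\cite{AC, En, Vi}).

For even $n\ge4$, no highly connected compact complex $n$-fold seems to be known, even in the rational sense. Such a manifold has positive Euler number, so it cannot be a torus bundle. Non-K\"ahler fourfolds with positive Euler number have been made by smoothing normal crossing varieties (\cite{Le, Sa}), but that work does not address the vanishing of low-degree cohomology. On the other hand, almost complex examples exist, and the rational homotopy types of simply connected almost complex manifolds are understood (\cite{AM, Mi}). For $n=4$, put
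$$M_k=\#^{2k}\,\HP^2\ \#\ \#^{2k-1}(S^4\times S^4)\qquad(k\ge1).$$
This manifold has Euler number $6k$ and signature $2k$, and $M_1$ is almost complex (\cite{MG}).

We solve the rational existence problem for $n=4$.

\begin{theorem}\label{A}
There is a simply connected compact complex fourfold $X$ such that
$$H_2(X,\Z[1/6])=H_3(X,\Z[1/6])=0.$$
It has Euler number $6$, signature $2$ and the rational homotopy type of $M_1$.
\end{theorem}

If a small fundamental group is allowed, the middle Betti number can be arbitrarily large, as it can for the threefolds of Clemens and Friedman.

\begin{theorem}\label{B}
For every $j\ge1$ there is a compact complex fourfold $X_j$ with fundamental group $\Z/2$ and the rational cohomology ring of $M_{4j}$.
\end{theorem}

We do not solve the integral problem: the torsion of $X$ at the primes $2$ and $3$ is not controlled here.

Each construction starts from one for $S^6$. Completing a family of non-algebraic tori by toroidal and multiple fibers is the plan of Alp\"oge and Claude (\cite{AC}), which Engel recast in terms of quotients of $\C^*$-bundles (\cite{En}). The local models are due to Mumford (\cite{Mu}) and Kodaira. With three-dimensional fibers there is a new difficulty, since the second cohomology of the fibers is a local system of rank $15$ and its first cohomology has to vanish. We achieve this with a pencil of curves of genus two having two binodal members. For Theorem \ref{B} we use the self-gluing of Viaclovsky and the Hopf transformation of Tsuji and Viaclovsky (\cite{Ts, Vi}), with a Kummer threefold in place of a $K3$ surface. We prove the four-dimensional versions that we need.

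The paper is arranged in the following way.

Section \ref{pre} contains the numerical restrictions on our fourfolds and some facts about sheaves on the sphere.

In Section \ref{tor}, we fill in a degenerating family of tori with a normal crossing variety and compute the cohomology of that variety in low degrees.

The fourfold $X$ is built in Section \ref{con} from hyperelliptic integrals. Its cohomology is computed in Section \ref{coh}, which proves Theorem \ref{A}.

Section \ref{inf} proves Theorem \ref{B}. It depends only on Section \ref{pre}.

In Section \ref{last}, we describe what is left open.

\section{Preliminaries}\label{pre}

Manifolds are connected. We write $e$, $\sigma$ and $\mathrm{Td}$ for the Euler number, the signature and the Todd genus. Throughout, $\K$ is an algebraically closed field of characteristic different from $2$ and $3$.

\begin{lemma}\label{num}
Let $M$ be a closed almost complex $8$-manifold with $b_1=b_2=b_3=0$. Then $e(M)=6k$ for some $k\ge1$, and
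$$\sigma(M)=2k+16\,\mathrm{Td}(M).$$
If $k=1$, then $\sigma(M)=2$. Whenever $\sigma(M)=2k$, the rings $H^*(M,\Q)$ and $H^*(M_k,\Q)$ are isomorphic.
\end{lemma}

\begin{proof}
The classes $c_1$ and $c_3$ are torsion, so the index theorem gives
$$\mathrm{Td}=\frac{3c_2^2-c_4}{720},\qquad \sigma=\frac{3c_2^2+14c_4}{45},\qquad \chi(\Omega^1)=4\,\mathrm{Td}-\frac{c_4}{6}.$$
These numbers are integers and $c_4=e=b_4+2>0$. This gives the first two claims. If $k=1$, then $|\sigma|\le b_4=4$, so $\mathrm{Td}=0$. Finally, indefinite unimodular forms of the same rank and signature are equivalent over $\Q$.
\end{proof}

A closed simply connected $8$-manifold with $b_2=b_3=0$ is formal (\cite{Ml}). So its rational homotopy type is determined by its rational cohomology ring.

Let $\mathcal F$ be a sheaf of $\K$-vector spaces on $\PP^1$ with finite-dimensional stalks. Suppose that it is locally constant outside a finite set $S$, with stalk $F$ and monodromy group $\Gamma$. Then
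\begin{equation}\label{euler}
h^0(\mathcal F)-h^1(\mathcal F)+h^2(\mathcal F)=2\dim F-\sum_{p\in S}(\dim F-\dim\mathcal F_p),
\end{equation}
and $H^2(\mathcal F)=H^2_c(\PP^1-S,\mathcal F)$ is dual to $(F^*)^\Gamma$. If all specialization maps $\mathcal F_p\to F$ are injective, then $H^0(\mathcal F)$ embeds in $F^\Gamma$.

\section{Tori as smoothings of normal crossing varieties}\label{tor}

Let $\Delta$ be a small disc with coordinate $z$.

\begin{definition}\label{type}
A holomorphic family of lattices $\Lambda_z\subset\C^3$ over $\Delta-\{0\}$ has \emph{type $r$}, where $1\le r\le3$, if it has a multivalued basis
$$a_1,\dots,a_r,\quad k_1,\dots,k_{6-2r},\quad b_1,\dots,b_r$$
with the following properties.
\begin{enumerate}
\item The functions $a_i$, $k_j$ and $\beta_i=b_i-\frac{\log z}{2\pi i}\,a_i$ extend holomorphically to $\Delta$.
\item The $a_i(0)$ are independent over $\C$, and the $k_j(0)$ form a real basis of $\C^3/\sum\C a_i(0)$.
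\end{enumerate}
\end{definition}

The first half of the next statement is Mumford's construction (\cite{Mu}), which does not need a polarization.

\begin{proposition}\label{fill}
Let $\Lambda_z$ have type $r$. After shrinking $\Delta$, the tori $Y_z=\C^3/\Lambda_z$ extend to a proper holomorphic map $Y\to\Delta$ from a complex manifold. The fiber $Y_0$ has normal crossings and the zero section extends over $0$. Moreover:
\begin{enumerate}
\item $e(Y_0)=6$ if $r=3$, and $e(Y_0)=0$ otherwise;
\item $H^j(Y_0,\K)\to H^j(Y_z,\K)$ is injective for $j\le3$;
\item $\dim H^1(Y_0,\K)=6-r$, and $\dim H^2(Y_0,\K)=11,9,9$ for $r=1,2,3$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} The hyperplanes $x_i\in\Z$ and $x_i-x_j\in\Z$ cut $\R^r$ into unimodular simplices with vertex set $\Z^r$. There are $r!$ of them modulo $\Z^r$. Place them at height one in $\R^{r+1}$ and take the cones over them. This fan defines a toric manifold $Z$, locally of finite type, with torus coordinates $(w_1,\dots,w_r,z)$. In the chart of each simplex, $z$ is the product of the coordinates. Let $Z_\Delta$ be the part of $Z$ over $\Delta$.

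Change the frame of $\C^3$ holomorphically so that the $a_i$ are the first $r$ standard vectors. The exponential identifies $\C^3/\sum\Z a_i$ with $(\C^*)^r\times\C^{3-r}$, with coordinates $(w,v)$. The group $\Z^{6-r}$ generated by the $k_j$ and $b_i$ acts on this space. Each $k_j$ acts by a translation that is holomorphic in $z$. Each $b_i$ acts by such a translation composed with $w_i\mapsto zw_i$, and the latter map preserves the fan. So the action extends to $Z_\Delta\times\C^{3-r}$.

Over $0<|z|\le\varepsilon<1$, consider
$$\Phi=\left(\frac{\log|w|}{\log|z|},\,v\right)\in\R^r\times\C^{3-r}.$$
In the chart of a simplex, the coordinates have absolute values $|z|^{x}$, where $x$ runs over the barycentric coordinates of $\log|w|/\log|z|$. Hence a subset of this dense region is relatively compact in $Z\times\C^{3-r}$ exactly when $\Phi$ is bounded on it. The group changes $\Phi$ by translations. The corresponding linear map $\R^{6-r}\to\R^r\times\C^{3-r}$ tends to an isomorphism as $z\to0$, by (2) of Definition \ref{type}. So for small $\varepsilon$ the action over $|z|\le\varepsilon$ is proper and cocompact. It is free because the group has no torsion. Let $Y$ be the quotient. The zero section $w=1$, $v=0$ extends, since $(0,1)$ spans a ray of the fan.

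\emph{Reduction to a product.} For $0\le\tau\le1$, replace $k_j(z),\beta_i(z)$ by $k_j(\tau z),\beta_i(\tau z)$, and then multiply $\beta_i$ and the first $r$ coordinates of $k_j$ by $\tau$. The construction is uniform in $\tau$. Patch the local vector fields $\partial/\partial\tau$ with a partition of unity. The resulting field annihilates $z$, and its flow shows that the diffeomorphism type of $Y$ over $\Delta$ does not depend on $\tau$. At $\tau=0$ we get the product of a real torus of dimension $6-2r$ with
$$Y'=Z_\Delta/\Z^r,\qquad u\cdot(w,z)=(z^uw,z).$$
The fiber $Y'_0$ is a finite union of torus orbits, of which $r!$ are points. This proves (1). By the K\"unneth formula, (2) and (3) will follow once we show that $H^j(Y',\K)\to H^j(Y'_z,\K)$ is injective for $j=1,2,3$, with images of dimensions
\begin{equation}\label{dims}
r,\qquad r^2,\qquad r\tbinom r2 .
\end{equation}

\emph{Upper bounds.} The scalings $z\mapsto\varepsilon z$ move any compact set into $Z_\Delta$, so $Z_\Delta$ has the cohomology of $Z$. The cubes $[-m,m]^r$ define an exhaustion of $Z$ by smooth semi-projective toric varieties. These are paved by affine spaces (see \cite[\S2]{HS}), so they have no odd cohomology and their $H^2$ is the Picard group. In the limit, $H^1(Z,\K)=H^3(Z,\K)=0$ and
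$$H^2(Z,\K)=\mathrm{Fun}/\mathrm{Aff}.$$
Here $\mathrm{Fun}$ is the space of all functions $\Z^r\to\K$ and $\mathrm{Aff}$ is the subspace of affine functions. The $\Z^r$-module $\mathrm{Fun}$ is coinduced, and its invariants lie in $\mathrm{Aff}$. Thus
$$H^p(\Z^r,H^2(Z,\K))=H^{p+1}(\Z^r,\mathrm{Aff})\qquad(p\ge0).$$
Put $L=\mathrm{Hom}(\Z^r,\K)$. The connecting maps of $0\to\K\to\mathrm{Aff}\to L\to0$ are wedge products up to sign, so they are surjective. Hence
$$H^p(\Z^r,\mathrm{Aff})=\ker\left(\wedge^pL\otimes L\to\wedge^{p+1}L\right)\qquad(p\ge1).$$
By the Cartan--Leray spectral sequence, the numbers (\ref{dims}) are upper bounds for $\dim H^j(Y',\K)$.

\emph{Lower bounds.} Let $a_i^*,b_i^*$ be the dual basis of $H^1(Y'_z,\K)$. The $b_i^*$ extend to $Y'$ because they come from the covering group. Let $B$ be an even symmetric integral matrix, and let $D_u\subset Z$ be the toric divisor of $u\in\Z^r$. Translations change the divisor $\sum_u\frac12B(u,u)D_u$ by divisors of monomials, and these monomials form a cocycle. So we get a line bundle on $Y'$. Its first Chern class on $Y'_z$ is $\pm\sum B_{ij}\,a_i^*\wedge b_j^*$, modulo products of the $b_i^*$.

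In degree two, the image of restriction therefore has dimension at least $\binom r2+\binom{r+1}2=r^2$. In degree three, it contains the triple products of the $b_i^*$ and the products of the above Chern classes with the $b_i^*$. The latter span a copy of $\ker(L\otimes\wedge^2L\to\wedge^3L)$, by exactness of the Koszul complex. So the image has dimension at least $r\binom r2$. The two bounds agree.
\end{proof}

\section{The fourfold $X$}\label{con}

Any sequence of real numbers that alternately increases and decreases is the sequence of critical values of a real polynomial whose critical points are real and simple (\cite{Da}). So there is a monic real sextic $f$ whose critical points $x_1<\dots<x_5$ have the values
$$-1,\quad 1,\quad -1,\quad 1,\quad -2.$$
Put $\Sigma=\{1,-1,-2\}$ and consider the affine curves
$$C_t:\ y^2=f(x)-t.$$
For $t\notin\Sigma$, $C_t$ is a curve of genus two with two punctures $\infty_\pm$, at which $y/x^3=\pm1$. For $t=1,-1,-2$ it has $2,2,1$ nodes. It is irreducible, because $f-t$ is not a square.

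The roots of $f$ are real. The preimages of the five intervals between them form a basis $c_1,\dots,c_5$ of $H_1(C_0,\Z)$. Orient them so that $c_i\cdot c_{i+1}=1$. The radical of the intersection form is generated by
$$\delta=c_1+c_3+c_5,$$
and after a simultaneous change of signs $\delta$ is a small loop around $\infty_+$ on which $\arg x$ increases. The cycle $c_i$ vanishes at $x_i$. Let $\tau_i$ be its Picard--Lefschetz transvection. Approach $1,-1,-2$ along the real axis, with a small detour around $-1$ in the last case. The monodromies are then
\begin{equation}\label{mono}
\tau_2\tau_4,\qquad \tau_1\tau_3,\qquad \tau_5 .
\end{equation}

Integration of the forms $\omega_j=x^jdx/y$, $j=0,1,2$, maps $H_1(C_t,\Z)$ to a subgroup $\Lambda^0_t\subset\C^3$. We use the same letter for a cycle and its period vector. With $\mathbf e=(0,0,1)$ we have $\delta=2\pi i\,\mathbf e$, and $\Lambda^0_t/\Z\delta$ is the period lattice of the Jacobian in $\C^3/\C\mathbf e$. So $\Lambda^0_t$ is a lattice in the kernel of a unique real linear form
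$$\nu_t:\C^3\to\R,\qquad \nu_t(\mathbf e)=1.$$

We need a sixth period. For large $\rho>0$, let $P_\pm(\rho)$ be the point with $x=\rho$ near $\infty_\pm$. A path from $\infty_-$ to $\infty_+$ gives a vector
$$\kappa=\lim_{\rho\to\infty}\left(\int_{P_-(\rho)}^{P_+(\rho)}(\omega_0,\omega_1,\omega_2)-2(\log\rho)\,\mathbf e\right).$$
It is holomorphic in $t$ and well defined modulo $\Lambda_t^0$. For a real constant $R$, put
$$\lambda=3\kappa+\bigl(\log(t-1)-R\bigr)\mathbf e,\qquad \Lambda_t=\Lambda^0_t+\Z\lambda.$$
The group $\Lambda_t$ is independent of the path and of the branch of the logarithm.

Near $t=\infty$ we write $t=s^{-6}$, and we use the coordinates $v'_j=s^{j-2}v_j$ on $\C^3$.

\begin{lemma}\label{lattice}
For large $R$, $\Lambda_t$ is a lattice for all $t\in\C-\Sigma$. It has types $3,2,1$ at $t=1,-1,-2$. In the coordinates $(s,v')$ it extends to a holomorphic family of lattices across $s=0$.
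\end{lemma}

\begin{proof}
We have $\nu_t(\lambda)=h(t)-R$, where $h(t)=3\nu_t(\kappa)+\log|t-1|$ is single-valued and continuous on $\C-\Sigma$.

Let $p\in\Sigma$, put $z=t-p$, and suppose that $C_p$ has $m$ nodes, with vanishing cycles $a_1,\dots,a_m$. Since $C_p$ is irreducible, $\Lambda^0_t$ has a basis consisting of the $a_i$, of $\delta$, of $4-2m$ cycles $k_j$ coming from a homology basis of the compact normalization, and of cycles $b_i$ dual to the $a_i$. The path defining $\kappa$ can be chosen away from the nodes. Then $a_i,\delta,k_j,\kappa$ are holomorphic at $z=0$. With suitable orientations, $b_i-\frac{\log z}{2\pi i}a_i$ is single-valued and grows at most logarithmically, so it is holomorphic too.

At $z=0$, regard these vectors as functionals on the forms $P(x)dx/y$ with $\deg P\le2$. Up to nonzero factors, the $a_i$ evaluate $P$ at the nodes and $\delta$ takes the coefficient of $x^2$. They are therefore independent over $\C$. Their common kernel is the space of holomorphic forms on the normalization. So the $k_j(0)$ form a real basis of $\C^3$ modulo the complex span of the $a_i(0)$ and $\delta$.

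As $z\to0$ in a sector, $b_i/\log|z|$ tends to $a_i(0)/2\pi i$. Hence $\nu_t$ tends to the real form $\nu_p$ that has $\nu_p(\mathbf e)=1$ and kills $\C a_i(0)$, $\delta$ and $k_j(0)$. Thus $h$ is continuous at $-1$ and $-2$, and tends to $-\infty$ at $1$.

At infinity, the substitution $x'=sx$, $y'=s^3y$ gives the curves
$$y'^2=s^6f(x'/s)-1,$$
which are smooth at $s=0$. Their forms satisfy $\omega_j=s^{2-j}\omega'_j$, and their regularized integral $\kappa'$ satisfies $\kappa\equiv\kappa'+2(\log s)\mathbf e$ in the coordinates $v'$. Modulo $\Lambda^0$,
\begin{equation}\label{infty}
\lambda\equiv3\kappa'+\bigl(\log(1-s^6)-R\bigr)\mathbf e.
\end{equation}
This is holomorphic at $s=0$, so $h$ is continuous at $\infty$.

We may now take $R>\max h$. Then $\nu(\lambda)$ never vanishes, which gives the first and last claims. At $t=-1$ and $t=-2$, Definition \ref{type} holds with $\delta$ and $\lambda$ added to the $k_j$. At $t=1$, it holds with $a_3=\delta$ and $b_3=\lambda$.
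\end{proof}

Fix such an $R$. By Proposition \ref{fill}, the tori $\C^3/\Lambda_t$ extend to a proper map $X_\C\to\C$ from a complex manifold, and this map has a section. Let $\gamma:\Lambda_t\to\Z$ be the homomorphism with kernel $\Lambda^0_t$ and $\gamma(\lambda)=1$.

Let $\mathcal T$ be the smooth family of tori over a small $s$-disc, and put $\zeta=e^{2\pi i/6}$. Near infinity, $X_\C$ is the quotient of $\mathcal T|_{s\ne0}$ by
$$g(s,v')=\left(\zeta s,\ \mathrm{diag}(\zeta^{-2},\zeta^{-1},1)\,v'\right).$$
On the curve $y'^2=x'^6-1$, the function $y'-x'^3$ has divisor $3(\infty_+-\infty_-)$. By Abel's theorem and (\ref{infty}), there is a lattice section $\lambda_\infty(s)$ with
$$\gamma(\lambda_\infty)=1,\qquad \lambda_\infty(0)\in\C\mathbf e.$$
It is $g$-invariant at $s=0$, and hence everywhere. Let $\tilde g$ be $g$ followed by translation by $\lambda_\infty/6$. It has order six. It generates a free action, because it shifts the character $\gamma:\mathcal T_0\to\R/\Z$ by $1/6$. Over $s\ne0$, the map
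$$\Psi(s,v')=\left(s,\ v'+\frac{\log s}{2\pi i}\,\lambda_\infty(s)\right)$$
is well defined and satisfies $\Psi g=\tilde g\Psi$. We use $\Psi$ to glue $\mathcal T/\langle\tilde g\rangle$ to $X_\C$, as in Kodaira's logarithmic transformation. The result is a compact complex fourfold with a holomorphic map
$$\pi:X\to\PP^1 .$$

\begin{proposition}\label{pi}
The fourfold $X$ is simply connected and $e(X)=6$.
\end{proposition}

\begin{proof}
Only the fiber over $1$ has nonzero Euler number, and that number is $6$.

The part of $X$ over $\C-\Sigma$ is the complement of a divisor. So its fundamental group $\Lambda_t\rtimes\pi_1(\C-\Sigma)$ maps onto $\pi_1(X)$. The second factor dies because the zero section extends over $\C$. Hence $\pi_1(X)$ is a quotient of the coinvariants of $\Lambda_t$. For the three monodromies $T$ in (\ref{mono}), the images of $T-1$ on $\Lambda_t^0$ are
\begin{equation}\label{span}
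\langle c_2,c_4\rangle,\qquad \langle c_1,c_3\rangle,\qquad \langle c_5\rangle .
\end{equation}
So $\Lambda^0_t$ dies as well. Finally, the zero section over a circle $|s|=\mathrm{const}$ is null-homotopic in $X_\C$. Its image under $\Psi$ is homotopic in $\mathcal T$ to $\lambda_\infty$. So $\lambda_\infty$ dies, and $\pi_1(X)$ is trivial.
\end{proof}

\section{The cohomology of $X$}\label{coh}

In this section cohomology has coefficients in $\K$. Write $\Lambda$ and $\Lambda^0$ for the lattices at $t=0$ tensored with $\K$, and let $\Gamma$ be the monodromy group. It is generated by unipotent elements, and it fixes $\delta$ and $\gamma$. The quotient $W=\Lambda^0/\K\delta$ is a symplectic space with basis $c_1,\dots,c_4$.

\begin{lemma}\label{sub}
The only $\Gamma$-submodules of $\Lambda$ are $0$, $\K\delta$, $\Lambda^0$ and $\Lambda$.
\end{lemma}

\begin{proof}
The vector $c_5=-c_1-c_3$ generates the module $W$, since
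$$(\tau_2\tau_4-1)c_5=\pm c_4,\qquad(\tau_1\tau_3-1)c_4=\pm c_3,\qquad(\tau_2\tau_4-1)c_1=\pm c_2.$$
A submodule $U$ of $W$ is stable under $\tau_5$, so $c_5\in U$ or $c_5\in U^\perp$. Hence $W$ is irreducible.

Now let $U\subset\Lambda^0$ be a submodule not contained in $\K\delta$. Then $U+\K\delta=\Lambda^0$. So $U$ contains the spaces (\ref{span}), and $U=\Lambda^0$.

Finally, let $U\not\subset\Lambda^0$, and choose $v\in U$ with $\gamma(v)=1$. Define intersection numbers of $\lambda$ with cycles by $\lambda\cdot c=3\,\kappa\cdot c$, using the path that defines $\kappa$. The Picard--Lefschetz formula then holds on $\Lambda$ modulo $\delta$. Since $v\cdot\delta=\pm3\ne0$, some $v\cdot c_i$ is nonzero. The vanishing cycles of each critical value are independent in $W$. So $(T-1)v$ lies in $\Lambda^0$ but not in $\K\delta$ for one of the three monodromies $T$. Thus $U\supset\Lambda^0$, and $U=\Lambda$.
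\end{proof}

\begin{lemma}\label{inv}
The $\Gamma$-invariants in each of
$$\Lambda,\quad\Lambda^*,\quad\wedge^2\Lambda,\quad\wedge^2\Lambda^*,\quad\wedge^3\Lambda^*$$
have dimension at most one. A nonzero invariant element of $\wedge^2\Lambda^*$ is nondegenerate.
\end{lemma}

\begin{proof}
The first two cases follow at once from Lemma \ref{sub}. The submodules have dimensions $0,1,5,6$, while alternating tensors have even rank. So a nonzero invariant $2$-form or bivector is nondegenerate. The Pfaffian vanishes somewhere on every pencil, so these two spaces of invariants have dimension at most one.

Let $u$ be an invariant $3$-form. Under $\wedge^4\Lambda^*\simeq\wedge^2\Lambda$, the form $\gamma\wedge u$ corresponds to an invariant bivector that is annihilated by $\gamma$. So it is zero, and $u=\gamma\wedge u'$ for a unique $2$-form $u'$ on $\Lambda^0$. This form is invariant. Its kernel is a nonzero submodule, so it contains $\delta$. Thus $u'$ is an invariant form on the irreducible module $W$, and Schur's lemma applies.
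\end{proof}

Put $\mathcal R^j=R^j\pi_*\K$. Its general stalk is $\wedge^j\Lambda^*$. Its stalk at $\infty$ is the space of $g$-invariants, where $g$ has eigenvalues $1,1,\zeta^{\pm1},\zeta^{\pm2}$. By Proposition \ref{fill}, the stalks have the following dimensions.
$$\begin{array}{c|c|cccc}
 &\text{general}& t=1 & t=-1 & t=-2 & t=\infty\\ \hline
\mathcal R^1 & 6 & 3 & 4 & 5 & 2\\
\mathcal R^2 & 15 & 9 & 9 & 11 & 3
\end{array}$$
The right-hand side of (\ref{euler}) is
$$12-(3+2+1+4)=2\quad\text{for }\mathcal R^1,\qquad 30-(6+6+4+12)=2\quad\text{for }\mathcal R^2 .$$
The second value is the reason for our choice of $f$. If the two nodes over $-1$ lay in different fibers, it would be $0$.

The specialization maps of $\mathcal R^j$ are injective for $j\le3$. So Lemma \ref{inv} gives $h^0,h^2\le1$ for $\mathcal R^1$ and $\mathcal R^2$, and $h^0\le1$ for $\mathcal R^3$. We conclude that
\begin{equation}\label{E2}
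h^0(\mathcal R^j)=h^2(\mathcal R^j)=1,\quad h^1(\mathcal R^j)=0\quad(j=1,2),\qquad h^0(\mathcal R^3)\le1.
\end{equation}

\begin{theorem}\label{van}
$H^2(X,\K)=H^3(X,\K)=0$.
\end{theorem}

\begin{proof}
Consider the multiplicative Leray spectral sequence $E_2^{p,j}=H^p(\PP^1,\mathcal R^j)$, and write $d$ for its differential $d_2$. The space $E_2^{0,1}$ is spanned by $\gamma$. The space $E_2^{0,2}$ is spanned by a section $q$ which is a nondegenerate $2$-form at a general point. By Proposition \ref{pi}, $d\gamma$ generates $E_2^{2,0}$.

The section $q^3$ defines a map $\K\to\mathcal R^6$ that is an isomorphism outside a finite set. It induces an isomorphism on $H^2$, so
$$(d\gamma)\,q^3\ne0\quad\text{in }E_2^{2,6}.$$
Since $\mathcal R^7=0$, we have $\gamma q^3=0$. Applying $d$ gives
$$(d\gamma)\,q^3=3\gamma q^2\,dq .$$
In particular $dq\ne0$. It also follows that
\begin{equation}\label{twothirds}
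q^2\,d(\gamma q)=(d\gamma)\,q^3-\gamma q^2\,dq=\tfrac23\,(d\gamma)\,q^3\ne0 .
\end{equation}
So $d(\gamma q)\ne0$. By (\ref{E2}), the maps $E_2^{0,1}\to E_2^{2,0}$ and $E_2^{0,2}\to E_2^{2,1}$ are bijective, $E_2^{0,3}\to E_2^{2,2}$ is injective, and $E_2^{1,1}=E_2^{1,2}=0$. Nothing survives in total degrees two and three.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Theorem \ref{van} holds in every characteristic other than $2$ and $3$. So $H_2(X,\Z)$ and $H_3(X,\Z)$ are finite, and their orders have no prime factor other than $2$ and $3$. The remaining claims follow from Proposition \ref{pi}, Lemma \ref{num} and formality.
\end{proof}

\section{The fourfolds $X_j$}\label{inf}

Let $E$ be an elliptic curve with origin $o$, and put $A=E^3$. Let $G\in SL_3(\Z)$ be the companion matrix of $x^3-x-1$, acting on $A$. Its eigenvalues $\alpha_1,\alpha_2,\alpha_3$ are units, and so are the numbers $1\pm\alpha_i$. For $n\in\Z^3$ we have
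\begin{equation}\label{res}
\alpha^n=1\iff n_1=n_2=n_3 .
\end{equation}
Indeed, a Galois conjugation makes any given $\alpha_i$ the real root. Taking absolute values then shows that $2n_i$ is the sum of the other two exponents. In particular, $G$ has no eigenvalue $1$ on $H^2(A,\Q)$ or on $H^4(A,\Q)$.

Let $\mathcal P$ be the Poincar\'e bundle on $E\times E$ whose restriction to the diagonal is $\mathcal O(2o)$. For a symmetric integral matrix $B$, put
$$P_B=\bigotimes_{k,l}(\mathrm{pr}_k,\mathrm{pr}_l)^*\mathcal P^{B_{kl}}.$$
Then $G^*P_B\simeq P_{G^TBG}$. The bundle $P_B$ is the square of a symmetric line bundle. So $-1$ has a unique lift to $P_B$ that acts trivially on the fibers over all $2$-torsion points. The map $B\mapsto B-G^TBG$ has determinant $\prod_{k\le l}(1-\alpha_k\alpha_l)=\pm1$. Hence we can choose $M=P_B$ with
$$M\otimes G^*M^{-1}\simeq\mathcal O(2o)\boxtimes\mathcal O(2o)\boxtimes\mathcal O(2j\,o).$$
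The even sections of this ample bundle have no base points. A general one, $\varphi$, defines a smooth connected surface $C$ that misses the $2$-torsion points. By adjunction,
$$e(C)=K_C^2=48j,\qquad\sigma(C)=-16j.$$

Give $M$ a Hermitian metric that is invariant under $-1$, and let $u>0$ be small. Following \cite[\S2]{Vi}, consider
$$\left\{(p,x,y)\ \middle|\ p\in A,\ x\in M_p,\ y\in M_{Gp}^{-1},\ xy=u\varphi(p),\ |x|\le1,\ |y|\le1\right\}.$$
This is a compact complex manifold with boundary, since $\varphi$ vanishes simply. Its boundary components $|x|=1$ and $|y|=1$ are disjoint. Near them, $(p,x)$ and $(p,y)$ are coordinates. Glue them by the biholomorphic map $(p,y)\mapsto(Gp,\,x=y^{-1})$. We obtain a compact complex fourfold $V$.

The negative of the above lift of $-1$ to $M$ induces an involution $\iota$ of $V$. It is free, since over the $2$-torsion points it changes the signs of the nonzero vectors $x$ and $y$. Put $\bar V=V/\iota$. The annulus over $0\in A$ gives an elliptic curve $D\subset\bar V$. Let $\mu$ be a loop in $D$ that lifts to $V$ and crosses the gluing locus once.

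\begin{lemma}\label{V}
With rational coefficients, $H_1(\bar V)$ has basis $\mu$, $H_2(\bar V)$ has basis $[D]$, and $H_3(\bar V)=0$. The normal closure of $\mu$ has index two in $\pi_1(\bar V)$. Moreover, $e(\bar V)=24j$ and $\sigma(\bar V)=8j$.
\end{lemma}

\begin{proof}
The circle acts holomorphically on $V$ by $(e^{i\theta}x,e^{-i\theta}y)$. The action is free outside its fixed set $\{x=y=0\}\simeq C$. The orbit space $Q$ is the mapping torus of $G$ on $A$. The Leray sequence of the orbit map is
$$\cdots\to H^k(Q)\to H^k(V)\to H^{k-1}(Q,C)\to H^{k+1}(Q)\to\cdots.$$
Take $\iota$-invariants. The odd cohomology of $A$ has none, so the Wang sequence shows that $H^k(Q)^\iota$ is $\Q$ for $k=0,1$ and zero for $2\le k\le5$. The Lefschetz theorem gives $H^1(C)^\iota=0$. Hence $H^1(Q,C)^\iota=H^1(Q)^\iota$ and $H^2(Q,C)^\iota=0$. So $b_1(\bar V)=b_2(\bar V)=1$ and $b_3(\bar V)=0$. The preimage of $D$ is the circle bundle over the loop of $Q$ traced by $0\in A$, and this loop detects $H^1(Q)^\iota$. By naturality of the sequence, $\mu$ and $[D]$ are nonzero.

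The orbits are null-homotopic because there are fixed points, so $\pi_1(V)=\pi_1(Q)=\Z^6\rtimes_G\Z$. This group is normally generated by $\mu$, since $1-G$ is invertible over $\Z$.

The normal weights along $C$ are $1$ and $-1$. The fixed point formula for the $\chi_y$-genus (\cite{Ko}) gives $\chi_y(V)=-y\,\chi_y(C)$. Thus $e(V)=48j$ and $\sigma(V)=16j$.
\end{proof}

We remove both $\mu$ and $[D]$ by a Hopf transformation (compare \cite{Ts} and \cite[\S4]{Vi} for threefolds).

\begin{lemma}\label{hopf}
There is a compact complex fourfold $X_j$ with a smooth divisor $H$, diffeomorphic to $S^1\times S^5$, such that $X_j-H\simeq\bar V-D$. The meridian of $H$ corresponds to $\mu$.
\end{lemma}

\begin{proof}
Choose linear coordinates $z$ at $0\in A$ in which $G=\mathrm{diag}(\alpha_i)$. Choose an even local frame of $M$ and put $\eta=\log x$. The germ of $\bar V$ along $D$ is the quotient of the germ along $\{z=0\}$ by
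$$(z,\eta)\mapsto(Gz,\eta+\ell(z)),\qquad \iota(z,\eta)=(-z,\eta+\pi i).$$
Here $\ell=-\log(u\varphi)$ is even and has positive real part. We choose its branch so that the first map represents $\mu$.

We first simplify $\ell=\sum\ell_nz^n$. When $1-\alpha^n$ is nonzero, it is an algebraic integer of degree at most six whose conjugates grow at most exponentially in $|n|$. Its norm has absolute value at least one, so $|1-\alpha^n|\ge c^{|n|}$ for a constant $c>0$. Therefore the even series
$$\psi=\sum_{\alpha^n\ne1}\frac{\ell_nz^n}{1-\alpha^n}$$
converges near $0$. Replace $\eta$ by $\eta+\psi(z)$. By (\ref{res}), $\ell$ becomes an even function of $m=z_1z_2z_3$. Both maps are now defined on the region $|m|<\varepsilon$, and we use this region as a model for the germ.

Choose logarithms $l_i$ of the $\alpha_i$ with sum zero, and put
$$\xi_i=e^{-l_i\eta/\ell}z_i,\qquad w=e^{2\pi i\eta/\ell}.$$
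These are coordinates on the quotient by the first map, and $m=\xi_1\xi_2\xi_3$. The second map becomes
$$\iota(\xi,w)=(N\xi,\rho w),\qquad N=\mathrm{diag}\bigl(-e^{-\pi il_i/\ell}\bigr),\qquad\rho=e^{-2\pi^2/\ell}.$$
The functions $N$ and $\rho$ are $\iota$-invariant. For small $\varepsilon$, $|\rho|$ stays in a compact subset of $(0,1)$. Take an integer $a>0$ such that the diagonal entries of $\rho^{-a}N$ have absolute value at least $2$, and put $\xi'=w^{-a}\xi$. Then
$$\iota(\xi',w)=(\rho^{-a}N\xi',\rho w),\qquad m=w^{3a}\xi_1'\xi_2'\xi_3'.$$
These formulas are holomorphic at $w=0$. They define an action of $\Z$ on $\{\xi'\ne0,\ |m|<\varepsilon\}$, which is free and proper because $\xi'$ is expanded. In the quotient, $H=\{w=0\}$ is a primary Hopf threefold, and its complement is our model with $D$ removed.

Along an orbit, $|\xi'|$ increases and $|w|$ decreases, both at controlled exponential rates. So a sequence of orbits tends to $H$ exactly when it tends to $D=\{\xi'=0\}$. Punctured neighborhoods of $H$ and of $D$ thus correspond, and replacing $D$ by $H$ gives a compact complex manifold. The meridian is the path from $\eta$ to $\eta+\ell$, which is $\mu$.
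\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $U=\bar V-D$. Since $D$ has real codimension six, $U$ has the same fundamental group as $\bar V$ and the same homology in degrees at most three. Adding $H$ kills the meridian, so $\pi_1(X_j)=\Z/2$ by Lemma \ref{V}.

With rational coefficients, the Thom isomorphism gives an exact sequence
\begin{align*}
0\to H_3(X_j)\to H_1(H)\to H_2(U)&\to H_2(X_j)\\
\to H_0(H)\to H_1(U)&\to H_1(X_j)\to0.
\end{align*}
The generator of $H_0(H)$ goes to $\mu$. The generator of $H_1(H)$ goes to the torus spanned by $\mu$ and the loop $\iota$, whose class is $\pm[D]$. Both maps are isomorphisms by Lemma \ref{V}. Hence $b_1(X_j)=b_2(X_j)=b_3(X_j)=0$.

Both $D$ and $H$ have zero Euler number and zero $H^4$. By additivity, $e(X_j)=24j$ and $\sigma(X_j)=8j$. Lemma \ref{num} completes the proof.
\end{proof}

\section{Can they be $3$-connected?}\label{last}

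By Lemma \ref{num}, all of our fourfolds have $\chi(\mathcal O)=0$. So none of them satisfies the $\partial\bar\partial$-lemma, which would force $\chi(\mathcal O)=1+h^{0,4}$.

The primes $2$ and $3$ enter the proof of Theorem \ref{van} through the multiplicity of the fiber at infinity, through Lemma \ref{sub}, and through the factor $2/3$ in (\ref{twothirds}). We do not claim that $X$ is $3$-connected. The integral problem remains open, and its smallest case is the following.

\begin{question}
Does $\HP^2\#\HP^2\#(S^4\times S^4)$ have a complex structure?
\end{question}

\end{document}
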